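\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,total={7in,9in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{example}[theo]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Kozlovski's Conjecture on Isentropes in Degree Seven and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d\ge 7$ and each $h\in(0,\log d)$, we construct a real polynomial of degree $d$, with real critical points and entropy $h$, that is not a limit of hyperbolic polynomials of the same degree and entropy. This proves a conjecture of Kozlovski in these degrees. All critical points but one are sent to superattracting cycles, and the entropy then prevents the last one from being attracted. The proof combines two constructions of piecewise linear models, one explicit and one arithmetic, with a fixed point argument for a Thurston pull-back operator in infinitely many variables.
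\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A recurring question in dynamics is whether the systems we understand best, the hyperbolic ones, are dense. In higher dimensions they are not. On the interval the answer is positive. In 1997, Graczyk and \'Swi\c atek \cite{GS} and Lyubich \cite{Ly} proved this for real quadratic polynomials, and in 2007, Kozlovski, Shen and van Strien \cite{KSS} proved it for polynomials of any degree with real critical points. A parallel line of work, going back to Milnor and Thurston \cite{MTh}, concerns the level sets of topological entropy, called \emph{isentropes}. Milnor and Tresser \cite{MTr} showed that cubic isentropes are connected, and Bruin and van Strien \cite{BS} extended this to all degrees. Thurston joined the two subjects by asking whether, in degree $d>2$, there is a dense set of entropy levels whose isentropes contain a dense set of hyperbolic maps, see \cite[Question 1]{K}. In 2019, Kozlovski \cite{K} conjectured something much stronger than a negative answer: hyperbolic maps are dense in \emph{no} isentrope of entropy $h\in(0,\log d)$.

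In this paper we prove Kozlovski's conjecture for every $d\ge7$. For $d=6$ we prove it outside the interval $(\log4,\log5)$. Our method does not reach that interval in degree six, nor the degrees $d\le5$.

Our construction resembles the work of de Faria, de Melo, Salom\~ao and Vargas \cite{FMSV} on Blaschke-type models. Both use surplus critical points and make them harmless by sending them to superattracting orbits. In Section~\ref{operator} we follow that work to realize combinatorics as a fixed point of the pull-back operator on a thickened simplex. We immobilize all critical points but one, and we extend the thickened simplex to infinitely many marked points, since the remaining critical orbit may be infinite.

The closest earlier work is \cite{K}. Kozlovski found that maps with a single active critical point can obstruct density, reduced his conjecture to a number-theoretic problem on piecewise linear maps, and argued that every isentrope should contain such a map. Theorem~\ref{transfer} below is a form of his obstruction, which we prove in the version we need. Our contribution is to produce the obstruction for every entropy. The hard cases are algebraic values of $e^h$. For instance, when $e^h$ is a Pisot number, every piecewise linear model defined over $\Q(e^h)$ is post-critically finite \cite[Section 2]{Th}, so one cannot hope to show that the active orbit is infinite. Following orbits at the other places of a number field is a technique from the theory of $\beta$-expansions, see \cite{Sch,BSi,Th}. We use it to exclude one orbit from falling onto another.

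\section{Definitions and main results}

Let $I=[0,1]$, and write $h(f)$ for the topological entropy of $f$.

\begin{defi}
Denote by $\PP_d$ the space of real polynomials $f$ of degree $d$ with $f(I)\subset I$, $f(0)=0$, $f(1)\in\{0,1\}$, and $d-1$ distinct critical points in $(0,1)$. A map $f\in\PP_d$ is \emph{hyperbolic} if each critical orbit converges to a hyperbolic attracting cycle.
\end{defi}

\begin{theo}\label{main}
Let $0<h<\log d$. Assume that $d\ge7$, or that $d=6$ and $h\notin(\log4,\log5)$. Then there is $f\in\PP_d$ with $h(f)=h$ such that no map $g\in\PP_d$ close to $f$ with $h(g)=h$ is hyperbolic.
\end{theo}

One often enlarges $\PP_d$ by allowing multiple critical points or a decreasing first lap. The space $\PP_d$ is open in these larger spaces, so hyperbolic maps are not dense in their isentropes either. In particular, Thurston's question has a negative answer for $d\ge6$.

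The proof goes through piecewise linear models. A \emph{system} of slope $\lambda>1$ is a list $(L_0,\dots,L_b)$, $b\ge2$, of affine maps of $\R$ whose slopes are alternately $\lambda$ and $-\lambda$, in either order. Its \emph{turning points} are the solutions $c_j$ of $L_{j-1}(c_j)=L_j(c_j)$. If $c_1<\dots<c_b$, the $L_j$ are the branches of a continuous map $T:\R\to\R$, which we call a \emph{zigzag}. Its laps are numbered $0,\dots,b$. For a word $U=j_1\cdots j_n$ we put $L_U=L_{j_n}\circ\dots\circ L_{j_1}$.

\begin{defi}\label{witness}
A zigzag $T$ is a \emph{witness} if it has a turning point $c_a$, called \emph{free}, such that the following hold. The other turning points are called \emph{frozen}.
\begin{itemize}
\item[(i)] There is a compact interval $J$ with $T(J)\subset\inte J$ and all $c_j\in\inte J$.
\item[(ii)] For each $i\ne a$, some iterate $T^n(c_i)$, $n\ge1$, is a turning point, and the first such iterate is a frozen point $c_{\sigma(i)}$. We record this as an equation $L_{w_i}(c_i)=c_{\sigma(i)}$, where $w_i$ lists the laps visited.
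\item[(iii)] If a system $(L_j')$ with the same slopes satisfies these $b-1$ equations, then there is a map $A(x)=sx+t$, possibly constant, with $L_j'\circ A=A\circ L_j$ for all $j$.
\item[(iv)] No iterate $T^n(c_a)$, $n\ge1$, is a turning point.
\end{itemize}
\end{defi}

Theorem~\ref{main} follows from the next two results.

\begin{theo}\label{exist}
For every $\lambda>1$ there is a witness of slope $\lambda$ with increasing first lap. It has five turning points if $\lambda\le4$, at most six if $4<\lambda<5$, and $\lfloor\lambda\rfloor$ if $\lambda\ge5$.
\end{theo}

\begin{theo}\label{transfer}
If there is a witness of slope $\lambda$ with increasing first lap and at most $d-1$ turning points, then the conclusion of Theorem~\ref{main} holds for $d$ and $h=\log\lambda$.
\end{theo}

Sections~\ref{small} and \ref{large} prove Theorem~\ref{exist}. Sections~\ref{operator} and \ref{final} prove Theorem~\ref{transfer}.

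\subsection{Classical facts}
We use four published results.
\begin{itemize}
\item[(F1)] Let $v_0=0$, let $v_d\in\{0,1\}$ be congruent to $d$ modulo $2$, and let $v_1,\dots,v_{d-1}\in I$ satisfy $(-1)^j(v_{j+1}-v_j)>0$ for $0\le j<d$. Then exactly one $f\in\PP_d$ has the ordered critical values $v_1,\dots,v_{d-1}$ \cite[Theorem 3.2]{MTr}. By uniqueness and compactness, $f$ depends continuously on them.
\item[(F2)] The entropy of a piecewise monotone interval map is the exponential growth rate of the lap numbers of its iterates. It equals $\log\lambda$ if all slopes are $\pm\lambda$, with $\lambda>1$ \cite{MSz}.
\item[(F3)] If $g:J\to J$ is piecewise monotone with $h(g)=\log\lambda>0$, there are a continuous non-decreasing surjection $\pi:J\to[0,1]$ and a piecewise affine map $S:[0,1]\to[0,1]$ with slopes $\pm\lambda$ such that $\pi\circ g=S\circ\pi$ \cite{MTh}.
\item[(F4)] Maps in $\PP_d$ have negative Schwarzian derivative. By Singer's theorem, the immediate basin in $I$ of an attracting cycle contains a critical point or an endpoint of $I$ \cite[Section II.6]{MS}.
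\end{itemize}

\section{Witnesses with small slope}\label{small}

Conjugation by $x\mapsto-x$ preserves witnesses and reverses the order of the laps. So a witness with five turning points can always be assumed to have an increasing first lap.

Let $2<\lambda<5$. We define a zigzag $T_0$ with $L_0(x)=\lambda x$, $c_1=1$ and $c_2=2$. Thus $T_0(1)=\lambda$ and $T_0(2)=0$.

\smallskip
\noindent\emph{Case A: $\lambda\le4$.} There is one more turning point, $c_3=1+\lambda/2$. Then $T_0(\lambda)=0$ and $T_0(c_3)\le\lambda$. Put $K=[0,\lambda]$ and call $c_3$ the \emph{loose} point.

\smallskip
\noindent\emph{Case B: $\lambda>4$.} Put $\theta=1+\lambda^{-1}+\dots+\lambda^{-N}$ and $t=2\theta/(\lambda-2\theta)$. As $N\to\infty$, the number $t$ increases to $2/(\lambda-3)\in(1,2)$. Fix $N\ge1$ with $t>1$. There are two more turning points, $c_3=2+t<\lambda$ and $c_4=2+2t$. Then $T_0(c_4)=0$ and $T_0(c_3)=\lambda t=\theta c_4$, so the orbit of $T_0(c_3)$ descends in the last lap and reaches $c_4$ in $N$ steps. Put $K=[0,\lambda t]$ and call $c_1$ the loose point.

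\smallskip
In both cases $T_0(K)=K$, and every non-trivial interval in $K$ has an iterate equal to $K$. Indeed, an interval with at most one interior turning point is lengthened by a factor of at least $\lambda/2>1$. So some iterate contains two turning points, and hence a local minimum. The next iterate contains a neighborhood of $0$ in $K$, which grows to cover $[0,\lambda]$ and then $K$.

\begin{lem}\label{first}
If no forward iterate of the loose point is $0$ or a turning point, there is a witness of slope $\lambda$ with five turning points.
\end{lem}

\begin{proof}
Keep $T_0$ on $K$ and make $0$ a turning point. In Case A, make $\lambda$ a turning point as well. Declare the loose point free. Properties (ii) and (iv) are immediate, and (i) holds for a small neighborhood of $K$.

For (iii), mark the data of the second system with primes and translate it so that its first turning point, which is fixed, is $0$. Put $s=c_1'$. The equation for $c_2$ gives $c_2'=2s$. In Case A, the last turning point is $\lambda s$ and has value $0$, so $c_3'=s(1+\lambda/2)$. In Case B, the equation for $c_4$ gives $c_3'=2s+t'$ and $c_4'=2s+2t'$ for some $t'$. The equation for $c_3$ reads $\lambda t'=\theta c_4'$, so $t'=st$. In both cases $A(x)=sx$ works.
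\end{proof}

In the remaining case we insert two turning points near $0$. Their positions are chosen so that one of them lands on a repelling fixed point, by an identity valid for every $\lambda$.

\begin{lem}\label{second}
If some forward iterate of the loose point is $0$ or a turning point, there is a witness of slope $\lambda$ with increasing first lap. It has five turning points in Case A and six in Case B.
\end{lem}

\begin{proof}
The union $X$ of the orbits of the turning points of $T_0$ is finite and contains $\partial K$. Let $q=2\lambda/(\lambda+1)$ be the fixed point in lap $1$, and let $z=2-1/\lambda$, so that $T_0(z)=1$. Put
\[
\varepsilon=\lambda^{-n}q,\qquad \delta=\lambda^{-n}(z-q)=\lambda^{-n}\frac{\lambda-1}{\lambda(\lambda+1)},
\]
where $n\ge1$ is so large that $X\cap(0,\varepsilon]=\emptyset$. Define $T=T_0$ on $[\varepsilon,\infty)$, and
\[
T(x)=\lambda(2\varepsilon-x)\ \text{ on }[\varepsilon-\delta,\varepsilon],\qquad T(x)=L_*(x):=\lambda(x+2\delta)\ \text{ on }(-\infty,\varepsilon-\delta].
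\]
Declare $\varepsilon$ free. We have $T(K)\subset K$ and $T(0)\in\inte K$, and (i) holds for $J=[-2\lambda\eta,\max K+\eta]$ with $\eta$ small.

Three orbits have to be followed. First, $\varepsilon$ moves up lap $0$ of $T_0$ and lands on $q$, which gives (iv). Second, $T(\varepsilon-\delta)=\lambda^{1-n}z$, so $\varepsilon-\delta$ lands on $z$ and then on $c_1$. Third, the inequality $(2\lambda+1)(\lambda-1)<2\lambda^2$ gives $T(0)=2\lambda\delta<\varepsilon-\delta$. Therefore
\[
T^2(0)=L_*^2(0)=2\lambda(\lambda+1)\delta=2(\lambda-1)\lambda^{-n}>\varepsilon .
\]
This point moves up to $2-2/\lambda\in(1,2)$, which is mapped to $c_2$. Each old turning point follows its $T_0$-orbit until it meets a turning point or $0$. This proves (ii).

For (iii), let $(L_j')$ satisfy the equations. We define a function $\alpha$ on the points whose orbit meets a turning point and avoids $\varepsilon$. At a frozen turning point, $\alpha$ is the corresponding turning point of $(L'_j)$. Elsewhere it is determined, going backwards, by
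\begin{equation}\label{alpha}
\alpha(T(x))=L_j'(\alpha(x))\qquad\text{for $x$ in the domain of the branch $L_j$.}
\end{equation}
The equations say that \eqref{alpha} holds at frozen turning points too.

The set $X$ cuts $K$ into edges. For an edge $E=[x,y]$ put $\ell_E=\alpha(y)-\alpha(x)$. By \eqref{alpha},
\[
\sum_{E'\subset T_0(E)}\ell_{E'}=\lambda\,\ell_E
\]
for every edge except possibly the one containing $0$. The transition matrix of $T_0$ is irreducible, and the edge lengths form a positive eigenvector with eigenvalue $\lambda$. By the Perron--Frobenius theorem, $\lambda$ is simple and has a positive left eigenvector. Pairing with it shows that the remaining equation holds too. Hence $\ell$ is proportional to the vector of lengths, and $\alpha$ agrees on $X$ with a map $A(x)=sx+t_0$.

It follows that $L_j'\circ A=A\circ L_j$ for the branches of $T_0$. Consequently $\alpha=A$ at $T^2(0)$ and at $T(\varepsilon-\delta)$, because these points reach an old turning point through old branches. The difference $\tau=L_*'\circ A-A\circ L_*$ is a constant, and
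\[
A(T^2(0))=L_*'L_*'(A(0))=A(T^2(0))+(\lambda+1)\tau .
\]
So $\tau=0$. Now \eqref{alpha} at $\varepsilon-\delta$ gives $\alpha(\varepsilon-\delta)=A(\varepsilon-\delta)$, and this determines the remaining branch.
\end{proof}

\begin{example}
\emph{For $\lambda=4$ and $n=1$, the turning points are $\frac{29}{80},\frac25,1,2,3$. The frozen orbits are
\[
\tfrac{29}{80}\mapsto\tfrac74\mapsto1,\qquad 1,3\mapsto4\mapsto0,\qquad 2\mapsto0\mapsto\tfrac3{10}\mapsto\tfrac32\mapsto2,
\]
and the free point $\frac25$ is mapped to the fixed point $\frac85$.}
\end{example}

Smaller slopes are reached by the classical square root construction.

\begin{lem}\label{root}
If there is a witness of slope $\lambda^2$ with five turning points, there is one of slope $\lambda$ with five turning points.
\end{lem}

\begin{proof}
Let $T$ be the given witness, normalized so that its first branch is $x\mapsto\lambda^2x$. By (i), $J\subset(0,\infty)$. Put $\beta=\max J$ and choose $\beta'<\beta$ with $T([0,\beta])\subset[0,\beta')$. The zigzag $S=-T/\lambda$ has the same turning points as $T$, and it maps $[-\beta'/\lambda,\beta]$ into its interior. The odd $S$-iterates of a turning point are negative, and the even ones are its $T$-iterates. This gives (ii) and (iv).

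If a system $(S_j')$ satisfies the equations of $S$, translate it so that $S_0'(x)=-\lambda x$. Then $(-\lambda S_j')$ satisfies the equations of $T$. The resulting map $A$ fixes $0$, so it also proves (iii) for $S$.
\end{proof}

Every $\lambda\in(1,2]$ has a power $\lambda^{2^k}$ in $(2,4]$. Thus Lemmas~\ref{first}, \ref{second} and \ref{root} prove Theorem~\ref{exist} for $\lambda<5$.

\section{Witnesses with large slope}\label{large}

In this section $\lambda\ge5$ and $b=\lfloor\lambda\rfloor$, so there is no turning point to spare. The free point will be $c_1$. Each of the others will lie on its own cycle, which spends almost all of its time near a fixed point. We use absolute values for which $\lambda$ is small to read the past of a point from its position. This will show that the orbit of $c_1$ cannot enter any of these cycles.

\subsection{Uniqueness of digits}
We repeatedly use the following fact. Let $e_k$, $k\le n$, be integers with $|e_k|\le4$, and with $|e_k|<4$ for all very negative $k$. Then
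\begin{equation}\label{lead}
\sum_{k\le n}e_k\lambda^k=0\ \text{ in }\R\quad\Longrightarrow\quad e_k=0\text{ for all }k.
\end{equation}
Indeed, the highest non-zero term outweighs all the others, since $4/(\lambda-1)\le1$.

We choose a finite non-empty set $\WW$ of absolute values on $\Q(\lambda)$, each with $|\lambda|_w<1$. If some embedding $\Q(\lambda)\to\R$ sends $\lambda$ to $1/\lambda$, then $\WW$ consists of the absolute value induced by it. This covers transcendental $\lambda$. It also covers algebraic $\lambda$ with a conjugate $\mu$ on the unit circle, because $1/\mu=\bar\mu$ is then a conjugate too. Otherwise $\WW$ consists of all places of the number field $\Q(\lambda)$ with $|\lambda|_w<1$, and it is non-empty by the product formula. Convergence \emph{at $\WW$} means convergence for every $w\in\WW$.

\begin{lem}\label{digits}
Let $\delta_k\in\{-1,0,1\}$, with $\delta_k=0$ for $k\le0$, and suppose that $\sum\delta_k\lambda^k$ converges at $\WW$ to $a\in\Q(\lambda)$. Then $a\ne1/2$. If $a=\sum a_k\lambda^k$ is a finite sum with integers $|a_k|\le2$, then $a_k=\delta_k$ for all $k$.
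\end{lem}

\begin{proof}
We treat $a=1/2$ as a sum with the single digit $a_0=1/2$, and in that case we double all coefficients before applying \eqref{lead}. For the first choice of $\WW$ we have $\sum(a_k-\delta_k)\lambda^{-k}=0$ in $\R$, and \eqref{lead} gives both claims.

For the second choice, put
\[
y_n=\lambda^{-n}\Big(a-\sum_{k<n}\delta_k\lambda^k\Big),\qquad\text{so that}\qquad y_{n+1}=\frac{y_n-\delta_n}{\lambda}.
\]
At $w\in\WW$ we have $y_n=\sum_{k\ge n}\delta_k\lambda^{k-n}$, which is bounded. At the places with $|\lambda|_w>1$, the recursion keeps $y_n$ bounded. The remaining places are non-archimedean, and there $|y_n|_w\le\max(1,|a|_w)$. Thus the $y_n$ have bounded height and take finitely many values.

Take $n<n'$ with $y_n=y_{n'}$, where $n$ is large and beyond the support of $(a_k)$. Let $(\tilde\delta_k)_{k\in\Z}$ be the periodic extension of $(\delta_k)_{n\le k<n'}$. The recursion gives $y_n=-\sum_{k<n}\tilde\delta_k\lambda^{k-n}$ in $\R$. Hence
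\[
\sum_{k<n}(a_k-\delta_k+\tilde\delta_k)\lambda^k=0 .
\]
By \eqref{lead} all these coefficients vanish. This excludes $a_0=1/2$. For integer digits it shows that $\tilde\delta_k=0$ for very negative $k$, and so for all $k$. Therefore $a_k=\delta_k$ for $k<n$, and $n$ is arbitrarily large.
\end{proof}

\subsection{Parameters and turning values}
Let $\kappa=(b+1-\lambda)/2\in(0,1/2]$. To $u\in\R^b$ with $u_1+\dots+u_b=\kappa$ we associate the system given by
\begin{equation}\label{inv}
L_j^{-1}(y)=\frac1\lambda\big(j-2(u_1+\dots+u_j)+y^{(j)}\big),\qquad y^{(j)}=\begin{cases}y,&j\text{ even},\\1-y,&j\text{ odd}.\end{cases}
\end{equation}
Its turning points are $c_j=(j-2(u_1+\dots+u_{j-1})-u_j)/\lambda$. Their values are $v_j=1-u_j$ for odd $j$ and $v_j=u_j$ for even $j$. The branches $L_0(x)=\lambda x$ and $L_b$ do not depend on $u$. If all $u_j\ge0$, we get a zigzag mapping $I$ into $I$ and $\partial I$ into $\partial I$. If all $u_j>0$, property (i) holds with $J=[\eta,1-\eta]$ for small $\eta$.

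\begin{lem}\label{base}
There are a parameter $u^0$ and words $U_2,\dots,U_b$ with the following properties.
\begin{itemize}
\item[(a)] At $u^0$ we have $c_b<v_1$, $u_i^0>0$ for odd $i$, and $u_i^0=0$ for even $i$.
\item[(b)] For even $i$, the word $U_i$ is empty. For odd $i\ge3$ it is $U_i'1$, where at $u^0$ the orbit of $v_i$ passes through the interiors of the laps listed in $U_i'$ and then lands on $c_2$.
\item[(c)] The affine map $u\mapsto(L_{U_i}^{-1}(0))_{2\le i\le b}$ has Lipschitz constant less than $1$ for the $\ell^1$ norm in the coordinates $u_2,\dots,u_b$.
\end{itemize}
\end{lem}

\begin{proof}
Consider first the zigzags $T_s$ with $u=(s,0,\kappa-s,0,\dots,0)$ and $0<s<\min(\kappa,1/\lambda)$. They satisfy $c_b=1-1/\lambda<v_1$. Put $y_n(s)=T_s^n(v_3)$. Suppose that on a parameter interval the points $y_0,\dots,y_{n-1}$ stay in fixed open laps. There $y_n$ is affine, and $|y_n'|\ge3^n$, because $|y_0'|=1$ and $|y'_{k+1}|\ge\lambda|y'_k|-2$. The turning points move with speed less than $1$, so $y_n$ meets each of them at most once.

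As long as $y_n$ meets at most one turning point, we discard the parameter where this happens and keep a piece of at least half the length. Since $(3/2)^n\to\infty$ and $y_n\in I$, this process stops. So for some $n$, on a parameter interval of this kind, $y_n$ crosses a whole lap $[c_j,c_{j+1}]$. Then $y_{n+1}$ runs between $0$ and a value that is at least $1/2>c_2$. Thus $y_{n+1}=c_2$ at an intermediate parameter $u^*$. Let $U_3'$ list the laps of $y_0,\dots,y_n$ there.

For odd $i\ge5$, let $U_i'$ be the first $N$ letters of the itinerary of the endpoint $1$. This itinerary is $bbb\cdots$ for even $b$ and $b00\cdots$ for odd $b$. By \eqref{inv}, the function $u\mapsto L_U^{-1}(0)$ has Lipschitz constant at most $2/(\lambda-1)\le1/2$ for every word $U$. For $U_i$ with odd $i\ge5$ the constant is $O(\lambda^{-N})$. This gives (c) for large $N$.

By (c), the equations $v_i=L_{U_i}^{-1}(0)$, $2\le i\le b$, have a unique solution $u^0$. They hold at $u^*$ up to $O(\lambda^{-N})$, so $u^0\to u^*$ as $N\to\infty$. Fix $N$ large. We have $u^0_i=0$ for even $i$, so $L_1^{-1}(0)=c_2$. Property (b) for $i=3$ is inherited from $u^*$, as are $c_b<v_1$ and $u_1^0,u^0_3>0$. For odd $i\ge5$, the successive preimages of $c_2$ along $U_i'$ lie in the interiors of the required outer laps. In particular $u_i^0>0$.
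\end{proof}

Fix an integer $R$ larger than the length of every $U_i$. For a large integer $m$, put $l_2=2m+1$ and $l_i=2m$ for $i\ge3$, and consider the equations
\begin{equation}\label{design}
v_i=L_{U_i}^{-1}(\omega_i),\qquad \omega_i:=\lambda^{-l_i}L_1^{-1}\big(\lambda^{-(m+iR-1)}c_i\big),\qquad 2\le i\le b.
\end{equation}
Each $\omega_i$ is an affine function of $u$ with coefficients $O(\lambda^{-2m})$. By Lemma~\ref{base}(c), there is a solution
\begin{equation}\label{close}
u=u^0+O(\lambda^{-2m}).
\end{equation}
Here $\omega_i=\lambda^{-l_i}(c_2+o(1))$, so all $u_i$ are positive. Let $T_m$ be the corresponding zigzag. It satisfies (i).

We have $v_2=\omega_2<\omega_i<v_1$ for $i\ge3$, and $v_2<\lambda^{-(m+iR-1)}c_i<v_1$ for $i\ge2$. So each use of $L_1^{-1}$ on these points gives an interior point of lap $1$. Since $c_b<v_1$, the divisions by $\lambda$ in \eqref{design} give interior points of lap $0$. The letters of $U_i'$ are followed by continuity. Hence $c_i$ is periodic under $T_m$, its cycle contains no other turning point, and its itinerary is
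\begin{equation}\label{cycle}
[\,*\,U_i\,]\ \ 0^{\,l_i}\ \ [\,1\,]\ \ 0^{\,m+iR-1}.
\end{equation}
The symbol $*$ is the step from $c_i$, which can be read as $i-1$ or as $i$. We call the two bracketed words the \emph{blocks} of the cycle. This proves (ii), with $c_1$ free.

A system with $L_0(x)=\lambda x$ has branches
\[
L_j(x)=\lambda\big((-1)^jx+\gamma_j\big),\qquad \gamma_0=0,\quad \gamma_j=2(c_1-c_2+\dots\pm c_j).
\]
The equations of Definition~\ref{witness}(ii) become
\[
c_i=\lambda^{m+iR}\big(2c_1-\lambda^{l_i}\omega_i\big),\qquad 2\le i\le b,
\]
where $\omega_i=L_{U_i}L_i(c_i)$ is now viewed as a linear form in $c_1,\dots,c_b$. Its coefficients lie in $\Z[\lambda]$ and do not depend on $m$. The matrix of these equations in the unknowns $c_2,\dots,c_b$ tends to the identity at $\WW$, so it is invertible for large $m$. Thus $c_1$ determines the solution, which proves (iii).

From now on we rescale $T_m$ so that $c_1=1/2$. Then all $c_i$ lie in $\Q(\lambda)$, and
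\begin{equation}\label{limit}
\lambda^{-m}c_i\to\lambda^{iR}\quad(i\ge2),\qquad\gamma_j\to1\quad(j\ge1)\qquad\text{at }\WW .
\end{equation}

\subsection{The free orbit}
For a point $z=T_m^t(c_1)$, let $z_k=T_m^{t-k}(c_1)$ and let $j_k$ be the lap of $z_k$. We assign a turning point to the lap on its left. Put $s_k=(-1)^{j_1+\dots+j_{k-1}}$. For $r\le t$,
\begin{equation}\label{past}
z=\sum_{k=1}^r s_k\gamma_{j_k}\lambda^k+s_{r+1}\lambda^rz_r .
\end{equation}
The $k$-th \emph{digit} of $z$, for $1\le k\le t$, is $\delta_k=0$ if $j_k=0$, and $\delta_k=s_k$ otherwise.

\begin{lem}\label{read}
The point $c_1$ is not periodic for large $m$. Moreover, suppose that along a sequence $m\to\infty$ the points $z=T_m^{t(m)}(c_1)$ converge at $\WW$ to a finite sum $a=\sum a_k\lambda^k$ with integers $|a_k|\le2$.
\begin{itemize}
\item[(a)] If all $|a_k|\le1$, then $t(m)\to\infty$.
\item[(b)] If $t(m)\to\infty$, then all $|a_k|\le1$, and for each $k\ge1$ we have $\delta_k=a_k$ for large $m$.
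\end{itemize}
\end{lem}

\begin{proof}
Suppose $t(m)\to\infty$. Every subsequence has a further one along which each $j_k$ is eventually constant. By \eqref{limit} and \eqref{past} with $r=t$, the limit of $z$ is then $\sum\delta_k\lambda^k$. So (b) follows from Lemma~\ref{digits}. If $c_1$ were periodic for infinitely many $m$, we could take $z=1/2$ and $t(m)\to\infty$, contradicting the same lemma.

If $t(m)=t$ along a subsequence, we obtain in the same way an identity
\[
a=\pm\tfrac12\lambda^t+\sum_{k<t}\delta_k\lambda^k
\]
in $\Q(\lambda)$. When all $|a_k|\le1$, doubling it contradicts \eqref{lead}, since the coefficient of $\lambda^t$ is odd. This proves (a).
\end{proof}

\begin{pro}\label{never}
For large $m$, the orbit of $c_1$ meets none of the cycles \eqref{cycle}.
\end{pro}

\begin{proof}
Suppose that it does for infinitely many $m$. We pass to subsequences freely. Let $z$ be the first point of the orbit that lies on one of the cycles, say on that of $c_i$. Then $z\neq c_1$. The point $z_1$ and the predecessor of $z$ on the cycle are distinct and have the same image. So they do not lie in a common closed lap.

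\smallskip
\noindent\emph{Step 1: the two pasts have the same digits.} Go backwards from $z$ along the cycle, $r\ge1$ steps, to the most recent starting point $y$ of a block. Let $j_1',\dots,j_r'$ be the laps met, and define $s_k'$ and $\delta_k'$ as before. The analogue of \eqref{past} is
\begin{equation}\label{past2}
z=\sum_{k=1}^r s_k'\gamma_{j_k'}\lambda^k+s'_{r+1}\lambda^ry .
\end{equation}
Either $y=c_i$ and $\lambda^{-m}y\to\lambda^{iR}$, or $y=\lambda^{l_i}\omega_i$ and $\lambda^{-m}y\to0$ at $\WW$.

If $r\to\infty$, then $j_1'=0$ and $z\to0$ at $\WW$. Lemma~\ref{read} gives $j_1=0$, a contradiction. So we may assume that $r$ and the $j_k'$ are constant. Then $z\to\sum_{k\le r}\delta_k'\lambda^k$. By Lemma~\ref{read}, the point $z_r$ is defined and $\delta_k=\delta_k'$ for $k\le r$. In particular $j_k=0$ if and only if $j_k'=0$. Hence $j_1$ and $j_1'$ are distinct and non-zero. So the step into $z$ belongs to a block, and $r\le R$. Also $j_r\ge1$. If $y=c_i$, we read $*$ as the value in $\{i-1,i\}$ nearer to $j_r$. We may assume that $j_1,\dots,j_r$ are constant.

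\smallskip
\noindent\emph{Step 2: their difference has a digit $2$.} Comparing \eqref{past} and \eqref{past2}, we get
\[
\pm z_r=\pm y+\sum_{k=1}^r\delta_k\,(\gamma_{j_k'}-\gamma_{j_k})\,\lambda^{k-r}.
\]
Each difference $\gamma_{j_k'}-\gamma_{j_k}$ is a sum of terms $\pm2c_p$, one for each turning point $c_p$ between the two laps, and all these have $p\ge2$. The sum is non-empty for $k=1$. After division by $\lambda^m$, such a term tends at $\WW$ to $\pm2\lambda^{pR+k-r}$. These exponents are pairwise distinct, because $r\le R$. If $y=c_i$, our reading of $*$ ensures that none of them equals $iR$. Therefore
\begin{equation}\label{two}
\lambda^{-m}z_r\to a=\sum a_k\lambda^k\quad\text{at }\WW,
\end{equation}
a finite sum with integers $|a_k|\le2$, at least one of which is $\pm2$.

\smallskip
\noindent\emph{Step 3: the orbit must have just begun.} Let $n$ be the number of consecutive steps in lap $0$ that immediately precede $z_r$. Then $\lambda^{-n}z_r$ is on the orbit of $c_1$. If $m-n\to\infty$ along a subsequence, this point tends to $0$ at $\WW$. By Lemma~\ref{read} it then has a predecessor in lap $0$, contrary to the choice of $n$. So $n\ge m-C$ for a constant integer $C$.

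Thus $\lambda^{C-m}z_r=T_m^{t}(c_1)$ for some $t=t(m)$, and by \eqref{two} this point tends to $\lambda^Ca$. That sum has a digit $\pm2$. By Lemma~\ref{read}(b), $t(m)$ is bounded, and we may take it to be constant.

Finally we return to the real coordinate on $I$. Since $j_r\ge1$, we have $z_r\in[c_1,1]$. So $T_m^t(c_1)$ lies between two positive constant multiples of $\lambda^{-m}$. But by \eqref{close}, it differs by $O(\lambda^{-2m})$ from a number independent of $m$, namely the corresponding iterate at $u^0$. These two statements are incompatible.
\end{proof}

Lemma~\ref{read} and Proposition~\ref{never} give (iv). So $T_m$ is a witness for large $m$, and Theorem~\ref{exist} is proved.

\section{Realizing infinite combinatorics -- the Thurston operator}\label{operator}

That polynomials realize the combinatorics of interval maps is classical \cite[Section II.4]{MS}. We need a precise form of this, which we obtain by the method of \cite[Section 6]{FMSV}. There, finitely many marked points are kept apart by gaps that depend on the time needed to reach a turning point. Here we mark every point of $I$, and a power of the distance plays the role of these gaps.

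\begin{pro}\label{realize}
Let $G:I\to I$ be continuous and piecewise affine, with $G(0)=0$, $G(1)\in\{0,1\}$, turning points $c_1<\dots<c_{d-1}$, and all slopes of modulus at least $\lambda>1$. Then there are $f\in\PP_d$ and a strictly increasing map $\xi:I\to I$ such that $f\circ\xi=\xi\circ G$ and the $\xi(c_j)$ are the critical points of $f$. Moreover, $h(f)=h(G)$.
\end{pro}

\begin{proof}
Let $C\ge1$ bound $|f'|$ and $|f''|$ on $I$ for all $f\in\PP_d$. Choose $\beta\ge1$ with $\lambda^\beta\ge C$, put $\varepsilon=d^{-\beta}$, and let
\[
W=\big\{\xi\in I^I:\ \xi(0)=0,\ \xi(1)=1,\ \xi(y)-\xi(x)\ge\varepsilon(y-x)^\beta\text{ for all }x<y\big\}.
\]
This set contains the identity, is convex, and is compact in the product topology.

For $\xi\in W$, (F1) gives $f_\xi\in\PP_d$ with critical values $\xi(G(c_j))$. For $x$ in the $j$-th lap of $G$, let $\hat\xi(x)$ be the point of the $j$-th lap of $f_\xi$ that is mapped to $\xi(G(x))$. This is consistent at turning points, which go to critical points. The map $\hat\xi$ is increasing and fixes $0$ and $1$. Each value $\hat\xi(x)$ depends continuously on finitely many values of $\xi$, so the operator $\xi\mapsto\hat\xi$ is continuous.

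We claim that $\hat\xi\in W$. If $x<y$ lie in one lap, then
\[
C\big(\hat\xi(y)-\hat\xi(x)\big)\ge|\xi(G(y))-\xi(G(x))|\ge\varepsilon\lambda^\beta(y-x)^\beta\ge C\varepsilon(y-x)^\beta .
\]
Otherwise, $[x,y]$ contains an interval $[x',y']$ of length at least $(y-x)/d$ that lies in one lap and has a turning point as an endpoint. The derivative of $f_\xi$ vanishes at the corresponding endpoint, so
\[
C\big(\hat\xi(y')-\hat\xi(x')\big)^2\ge\varepsilon\lambda^\beta(y'-x')^\beta\ge C\varepsilon^2(y-x)^\beta .
\]
Hence $\hat\xi(y)-\hat\xi(x)\ge\varepsilon(y-x)^{\beta/2}\ge\varepsilon(y-x)^\beta$, as claimed.

By the Schauder--Tychonoff theorem, a continuous self-map of a non-empty compact convex subset of a locally convex space has a fixed point. Let $\xi$ be one, and put $f=f_\xi$. Then $f\circ\xi=\xi\circ G$. A point $\xi(z)$ has a preimage in the $j$-th lap of $f$ exactly when $z$ has one in the $j$-th lap of $G$. So $f^{-1}(\xi(z))=\xi(G^{-1}(z))$, and $f^n$ and $G^n$ have the same number of turning points. By (F2), $h(f)=h(G)$.
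\end{proof}

\section{Proof of main theorem}\label{final}

We first prove Theorem~\ref{transfer}. Let $T$ be a witness of slope $\lambda$ with increasing first lap and $b\le d-1$ turning points, and let $J$ be as in (i).

\subsection{The polynomial}
Rescale so that $J=[\eta,1-\eta]$ with $\eta$ small. Extend $T|_J$ to a piecewise affine map $G:I\to I$ with $G(0)=0$, $G(1)\in\{0,1\}$ and $d$ laps. We place the $d-1-b$ surplus turning points in $(1-\eta,1)$. Their values alternate between two points of $\inte J$, one on each side of $T(1-\eta)$. For small $\eta$ the new slopes have modulus larger than $\lambda$.

Let $f$ and $\xi$ be given by Proposition~\ref{realize}, and put $J'=[\xi(\eta),\xi(1-\eta)]$. Every $g\in\PP_d$ close to $f$ maps $J'$ into $\inte J'$ and has all its critical values in $\inte J'$. It has exactly $b$ critical points in $J'$, which we call $c_j(g)$. They are close to the points $\xi(c_j)$, where $c_1,\dots,c_b$ are the turning points of $T$.

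We claim that $h(g)=h(g|_{J'})$. Let $U$ be a component of $I\setminus J'$. The part of $U$ that is not mapped into $J'$ is one interval, and it is mapped monotonically onto a component $U'$ of $I\setminus J'$. So the lap numbers satisfy
\[
\ell(g^n|_U)\le\ell(g^{n-1}|_{U'})+d\,\ell(g^{n-1}|_{J'}),
\]
and the claim follows from (F2). The same argument applies to $G$ and $J$. Hence $h(f)=h(G)=h(T|_J)=\log\lambda$.

\subsection{Its neighbors in the isentrope}
Let $g$ be close to $f$, with $h(g)=\log\lambda$. Apply (F3) to $g|_{J'}$, obtaining $\pi$ and $S$.

If an orbit of $g$ in $J'$ converges to a cycle $O$, its image under $\pi$ converges to the cycle $\pi(O)$ of $S$. Near that cycle, $S$ multiplies the distance to it by $\lambda$. So the image orbit lands on $\pi(O)$. Only countably many points do so. Therefore \emph{$\pi$ is constant on every interval in $J'$ contained in the basin of an attracting cycle}.

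There is a system $(L_j')$, with the same slopes as $T$, such that $\pi\circ g=L_j'\circ\pi$ on the $j$-th lap of $g|_{J'}$. (If $\pi$ collapses that lap, $L'_j$ is determined by its slope and one value.) Its turning points are $\pi(c_j(g))$.

Let $c_i$ be frozen, and let $n$ be the length of $w_i$. By (ii), the critical point $\xi(c_{\sigma(i)})$ of $f$ lands on a superattracting cycle. So a fixed interval $V\subset J'$ around it lies in the basin of an attracting cycle of $g$, for all $g$ close to $f$. For such $g$, the orbit of $c_i(g)$ follows the word $w_i$, and both $g^n(c_i(g))$ and $c_{\sigma(i)}(g)$ lie in $V$. As $\pi$ is constant on $V$, the system $(L_j')$ satisfies the equations in (ii).

Let $A(x)=sx+t$ be given by (iii). Since $\pi(c_j(g))=A(c_j)$, we have $s\ge0$. If $s=0$, then $|S(y)-t|=\lambda|y-t|$ for all $y\in[0,1]$, which is impossible. So we may replace $\pi$ by $A^{-1}\circ\pi$. We obtain
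\[
\pi\circ g=T\circ\pi\ \text{ on }J',\qquad \pi(c_j(g))=c_j,
\]
and $Y=\pi(J')$ is an interval with $T(Y)\subset Y$.

Suppose now that $g$ is hyperbolic. Then $c_a(g)$ is attracted to a cycle $O\subset J'$, and the $T$-orbit of the free point $c_a$ lands on $\pi(O)$. By (iv), $\pi(O)$ contains no turning point. By (F4), the component of the basin containing some $p\in O$ contains a critical point of $g$ or an endpoint of $I$. This point is not in $J'$, since otherwise $\pi(p)$ would be a turning point. So the component contains an endpoint of $J'$, and $\pi(p)\in\partial Y$.

An interior point of $Y$ that is not a turning point is mapped to an interior point. Hence $\pi(O)\subset\partial Y$. The first lap of $T$ is increasing, so the two endpoints of $Y$ are not exchanged. Thus $\pi(p)$ is a fixed point in an increasing outer lap of $T$. It belongs to $J$, because it lies on the orbit of $c_a$. But then the endpoint of $J$ in that lap is not mapped into $\inte J$, which contradicts (i). So $g$ is not hyperbolic, and Theorem~\ref{transfer} is proved.

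\subsection{Conclusion}
Let $d$ and $h$ be as in Theorem~\ref{main}, and put $\lambda=e^h$. The witness given by Theorem~\ref{exist} has five turning points if $\lambda\le4$, and here $d\ge6$. It has at most six if $4<\lambda<5$, and here $d\ge7$. It has $\lfloor\lambda\rfloor\le d-1$ if $5\le\lambda<d$. In each case Theorem~\ref{transfer} applies. This proves Theorem~\ref{main}. \qed

\end{document}
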